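\documentclass[a4paper,oneside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathbf n}
\newcommand{\m}{\mathbf m}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\gh}{\mathfrak g}
\newcommand{\ind}[1]{\mathbf 1[#1]}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}{\operatorname{Av}}

\title{Random Currents and the Anomalous Dimension\\ of the Three-Dimensional Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The critical two-point function of the nearest neighbor Ising model on $\Z^3$ is proved to be at most $C|x|^{-1-\eta_0}$ for some $\eta_0>0$. The model therefore has a strictly positive anomalous dimension. Neither the existence of critical exponents nor that of a scaling limit is assumed. It follows that the correlation length diverges with an exponent larger than $1/2$, and that the spontaneous magnetization is H\"older continuous at $\beta_c$ with an exponent larger than $1/4$. The proof confronts two estimates on the four-point Ursell function. Random currents give a lower bound, valid for every Ising ferromagnet. Reflection positivity shows that this bound would fail if the two-point function followed the free field's law $1/|x|$ over a long range of scales.
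\end{abstract}

\section{Introduction}

The classical theory of critical points treats the order parameter as a free field. In three dimensions it predicts that critical correlations decay like $1/|x|$. Fisher \cite{Fis64} proposed that the true decay is faster by a power, $|x|^{-1-\eta}$. A nonzero value of the \emph{anomalous dimension} $\eta$ is a basic prediction of the renormalization group \cite{Wil72}, and for the Ising model the conformal bootstrap gives $\eta\approx0.0363$ \cite{KPSV16}. The rigorous counterpart of these predictions has been the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS76}, which says that $\eta\ge0$.

The purpose of this paper is to prove that the inequality is strict. The main tool is the random current representation. It expresses the deviation from Gaussian statistics as the probability that two currents are connected \cite{Aiz82}, and it has mostly been used to bound this probability from above. We bound it from below, by comparing it with an intersection probability for independent clusters.

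The conclusion is specific to low dimensions. In dimensions $d\ge4$ the infrared bound is known to give the correct exponent \cite{DP25}.

\subsection{Notation}

On a finite graph with vertex set $V$ and couplings $J_{xy}>0$ on its edges, the Ising measure gives $\sigma\in\{-1,1\}^V$ a weight proportional to $\exp(\sum J_{xy}\sigma_x\sigma_y)$. We write $\av{\cdot}$ for its expectation and abbreviate $\av{xy}:=\av{\sigma_x\sigma_y}$. The Ursell function is
\[
U_4(x,y,z,t):=\av{\sigma_x\sigma_y\sigma_z\sigma_t}-\av{xy}\av{zt}-\av{xz}\av{yt}-\av{xt}\av{yz}.
\]

On $\Z^3$ we use the weight $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x)$ with $h\ge0$, and denote by $\av{\cdot}_{\beta,h}$ the infinite volume limit with free boundary conditions. Let
\[
m(\beta,h):=\av{\sigma_0}_{\beta,h},\qquad m^*(\beta):=\lim_{h\searrow0}m(\beta,h),\qquad \beta_c:=\inf\{\beta:m^*(\beta)>0\}.
\]
Aizenman, Duminil-Copin and Sidoravicius \cite{ADS15} proved that $m^*(\beta_c)=0$ and that the Gibbs state at $\beta_c$ is unique. Its two-point function is
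\[
G(x):=\av{\sigma_0\sigma_x}_{\beta_c,0}.
\]
For $\beta<\beta_c$ the susceptibility and the correlation length are defined by
\[
\chi(\beta):=\sum_x\av{\sigma_0\sigma_x}_{\beta,0},\qquad \xi(\beta)^{-1}:=-\lim_{n\to\infty}\tfrac1n\log\av{\sigma_0\sigma_{ne_1}}_{\beta,0}.
\]
We write $|x|$ for the Euclidean norm, $\|x\|$ for the supremum norm, and $\Lambda_n:=\{x\in\Z^3:\|x\|\le n\}$. Constants $c,C>0$ may change from line to line.

\subsection{The question of anomalous decay}

The infrared bound gives $G(x)\le C/|x|$. This is the input from which \cite{ADS15} derives the continuity of the phase transition. Two questions arise.
\begin{enumerate}
\item[Q1:] Does $G$ decay faster than the infrared bound by a power of the distance?
\item[Q2:] At what rate does the magnetization vanish at the critical point?
\end{enumerate}
They are linked by the scaling relations. With $m(\beta_c,h)\approx h^{1/\delta}$, these predict $\delta=(5-\eta)/(1+\eta)$, so that $\eta>0$ corresponds to $\delta<5$. We answer Q1 affirmatively, and then use the answer to prove $\delta<5$.

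\subsection{Statement of the main results}

\begin{theorem}\label{thm:main}
For the nearest neighbor Ising model on $\Z^3$ there exist $\eta_0\in(0,1)$ and $C<\infty$ such that for all $\beta\le\beta_c$ and $x\ne0$,
\begin{equation}\label{eq:main}
\av{\sigma_0\sigma_x}_{\beta,0}\ \le\ \frac{C}{|x|^{1+\eta_0}}.
\end{equation}
\end{theorem}

The proof rests on a general inequality. For vertices $x_1,\dots,x_4$ and a finite set $S$, define the diagrams
\[
\mathsf T_S:=\sum_{u\in S}\ \prod_{i=1}^4\av{x_iu},\qquad
\mathsf D_S:=\sum_{u,v\in S}\av{uv}^2\sum_{\substack{I\subset\{1,2,3,4\}\\|I|=2}}\ \prod_{i\in I}\av{x_iu}\prod_{j\notin I}\av{x_jv}.
\]
Aizenman's tree diagram bound \cite{Aiz82} states that $0\le-U_4\le2\mathsf T_V$. The following is a bound in the opposite direction.

\begin{theorem}\label{thm:ursell}
For any ferromagnetic Ising model on a finite connected graph, any $x_1,\dots,x_4\in V$ and any nonempty $S\subset V$,
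\begin{equation}\label{eq:ursell}
-U_4(x_1,x_2,x_3,x_4)\ \ge\ \frac{\mathsf T_S^2}{4\,\mathsf D_S}.
\end{equation}
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item[i.] For finite $S$, inequality \eqref{eq:ursell} passes to the infinite volume limit with free boundary conditions.
\item[ii.] Suppose that $G(x)$ is comparable to $1/|x|$. If the four points and $S$ are at scale $R$, then in three dimensions $\mathsf T_S$ and $\mathsf D_S$ are of order $R^{-1}$ and $1$. Hence $|U_4|\ge cR^{-2}$, which is the size of the Gaussian terms. On the other hand, a reflection positive field with a harmonic two-point function is Gaussian. Theorem~\ref{thm:main} comes from a version of this contradiction that needs only a finite range of scales.
\item[iii.] The length of that range is obtained by compactness, so we get no numerical value for $\eta_0$. We also do not prove that $\log G(x)/\log|x|$ converges.
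\end{enumerate}

\subsection{Applications to the other critical exponents}

Let $\eta_0$ be any number in $(0,1)$ for which \eqref{eq:main} holds. The classical theory predicts $\xi(\beta)\approx(\beta_c-\beta)^{-\nu}$ with $\nu=1/2$. This is now excluded.

\begin{corollary}\label{cor:nu}
For every $\eta\in(0,\eta_0)$ there is $c>0$ such that for all $\beta<\beta_c$ close to $\beta_c$,
\[
\xi(\beta)\ \ge\ c\,(\beta_c-\beta)^{-1/(2-\eta)}.
\]
\end{corollary}

The next statement is a quantitative form of the continuity theorem of \cite{ADS15}.

\begin{theorem}\label{thm:mag}
There is $C<\infty$ such that for all $h>0$ and $\beta>\beta_c$,
\[
m(\beta_c,h)\ \le\ C\,h^{1/(5-2\eta_0)},\qquad m^*(\beta)\ \le\ C\,(\beta-\beta_c)^{1/(4-2\eta_0)}.
\]
\end{theorem}

In the language of exponents, $\nu>1/2$, $\delta<5$, and the exponent of $m^*$ exceeds $1/4$. The predicted values are about $0.630$, $4.79$ and $0.326$ \cite{KPSV16}. Our arguments do not show that the susceptibility exponent exceeds its classical value $1$.

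\subsection{Past results on the critical two-point function}

In two dimensions the exact solution gives decay with exponent $1/4$. In dimensions $d\ge5$ Duminil-Copin and Panis \cite{DP25} proved that the critical two-point function is comparable to $|x|^{2-d}$. For $d=4$ they proved the same up to a logarithm. For $d=3$ they showed that $\eta\le1/2$ if $\eta$ exists. The inequalities of Buckingham and Gunton and of Fisher \cite{BG69,Fis69} imply that in three dimensions the exponents cannot all be classical, but they are compatible with $\eta=0$. Reehorst \cite{Ree26} recently certified the bounds $0.011<\eta<0.080$, under the hypothesis that the model has a scaling limit described by a suitable conformal field theory. We know of no earlier unconditional improvement of the exponent in the infrared bound.

Concerning Q2, polynomial upper bounds in three dimensions on the one-arm probability and on the magnetization in a field were obtained recently in \cite{OA26}. Lower bounds on higher Ursell functions go back to Aizenman and Fern\'andez \cite{AF86}. Their estimate loses a higher power of the bubble diagram than \eqref{eq:ursell}.

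Several ideas are borrowed. From Aizenman and Duminil-Copin \cite{AD21} we take the sliding-scale infrared bound, the use of diagonal reflections, and second moment estimates for double currents. Lemma~\ref{lem:exchange} adapts to currents the exchange argument by which Lyons, Peres and Schramm \cite{LPS03} compared intersections of random walks with those of their loop erasures. The principle that a free two-point function forces a free field is the Jost--Schroer theorem \cite{FJ60,Poh69}. We prove the version that we need, since rotation invariance is not available.

\section{The random current representation and its intersection properties}

In this section $(V,E)$ is a finite connected graph with positive couplings.

\subsection{The random current representation}

\begin{definition}
A \emph{current} is a function $\n:E\to\{0,1,2,\dots\}$. Its weight is $w(\n):=\prod_eJ_e^{\n_e}/\n_e!$. Its set of \emph{sources} $\partial\n$ consists of the vertices $x$ for which $\sum_{e\ni x}\n_e$ is odd. The \emph{cluster} $C_\n(x)$ is the set of vertices connected to $x$ by edges with $\n_e>0$.
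\end{definition}

For $W\subset V$, a current on $W$ is one supported on the edges with both ends in $W$. Let $Z_W(A)$ be the total weight of the currents on $W$ with $\partial\n=A$, and let $Z_W:=Z_W(\emptyset)$. We write $xy$ for the source set $\{x\}\triangle\{y\}$. The two-point function of the model restricted to $W$ is
\[
\av{xy}_W=Z_W(xy)/Z_W\qquad(x,y\in W),
\]
and we set $\av{xy}_W:=0$ if $x\notin W$ or $y\notin W$. By Griffiths' inequality, $\av{xy}_W\le\av{xy}$.

Let $\PP^A$ be the law proportional to $w$ on currents on $V$ with sources $A$, and let $\PP^{A,B}:=\PP^A\otimes\PP^B$. Under $\PP^{A,B}$, connections and clusters refer to the sum of the two currents.

We often decompose according to a cluster. If a cluster of $\n_1+\n_2$ equals $K$, both currents vanish on the edges between $K$ and $V\setminus K$. Their weights then factorize over $K$ and $V\setminus K$.

\begin{lemma}[Switching lemma \cite{GHS70,Aiz82}]\label{lem:switch}
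Let $F\subset E$, and let $\Phi\ge0$ be a function of $\n_1+\n_2$ and of the restriction of $\n_1$ to $F$. Then
\[
\sum_{\partial\n_1=A,\ \partial\n_2=B}w(\n_1)w(\n_2)\,\Phi\ \ind{u\leftrightarrow v\text{ in }\n_1+\n_2\text{ without using }F}
\]
is unchanged when $(A,B)$ is replaced by $(A\triangle uv,\,B\triangle uv)$.
\end{lemma}

\begin{proof}
Fix $\m=\n_1+\n_2$ and view it as a multigraph. We have $w(\n_1)w(\n_2)=w(\m)\prod_e\binom{\m_e}{\n_{1,e}}$, so the sum over $\n_1$ is a sum over subgraphs of $\m$ whose odd vertices form the set $A$. Choose a path from $u$ to $v$ in $\m$ that avoids $F$. Taking the symmetric difference with this path is a bijection onto the subgraphs whose odd vertices form $A\triangle uv$, and it preserves $\Phi$.
\end{proof}

We use three standard consequences. For $\Phi$ a function of the sum of the two currents,
\begin{equation}\label{eq:palm}
\av{xy}\,\EE^{xy,\emptyset}\big[\Phi\,\ind{u\in C(x)}\big]=\av{xu}\av{uy}\,\EE^{xu,uy}[\Phi].
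\end{equation}
The Ursell function is given by \cite{Aiz82}
\begin{equation}\label{eq:U4}
-U_4(x,y,z,t)=2\av{xy}\av{zt}\,\PP^{xy,zt}[x\leftrightarrow z].
\end{equation}
Finally (see \cite[Proposition A.3]{AD21}, or Appendix~\ref{app:two}),
\begin{equation}\label{eq:two}
\av{xy}\,\PP^{xy,\emptyset}[u,v\in C(x)]\ \le\ \av{uv}\big(\av{xu}\av{vy}+\av{xv}\av{uy}\big).
\end{equation}

\subsection{Decoupling the two clusters}

Formulas \eqref{eq:palm} and \eqref{eq:two} allow one to study the intersections of two independent double currents, which involve four currents in all. Formula \eqref{eq:U4} involves only two. We bridge the difference in two steps. The first is an application of the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:CS}
Let $x,y\in V$ and $A\subset V$. Let $\n_1$ have law $\PP^{xy}$, and let $\n_2$ be an independent sourceless current with law proportional to $w$. Denote the probability of $\{C_{\n_1+\n_2}(x)\cap A=\emptyset\}$ by $q_0(A)$ if $\n_2$ is a current on $V$, and by $q_1(A)$ if $\n_2$ is a current on $V\setminus A$. Then
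\[
q_1(A)^2\le q_0(A).
\]
\end{lemma}

\begin{proof}
We may assume $x,y\notin A$, since otherwise both sides vanish. For $K\ni x,y$, let $\Omega(K)$ be the total weight of the pairs of currents on $K$ that have sources $xy$ and $\emptyset$ and whose sum connects all of $K$. Decompose according to the cluster of $x$. With sums running over $K\subset V\setminus A$,
\begin{align*}
\sum_K\Omega(K)\,Z_{V\setminus K}^2&=q_0(A)\,Z_V(xy)\,Z_V,\\
\sum_K\Omega(K)\,Z_{V\setminus K}\,Z_{V\setminus(A\cup K)}&=q_1(A)\,Z_V(xy)\,Z_{V\setminus A},\\
\sum_K\Omega(K)\,Z_{V\setminus(A\cup K)}^2&=Z_{V\setminus A}(xy)\,Z_{V\setminus A}.
\end{align*}
The square of the second sum is at most the product of the other two. Hence $q_1(A)^2\le q_0(A)\av{xy}_{V\setminus A}/\av{xy}\le q_0(A)$.
\end{proof}

Let $\PP$ be the law of four independent currents $\n_1,\n_2,\n_3,\n_4$ with sources $xy$, $zt$, $\emptyset$, $\emptyset$. Put
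\[
\mathcal C:=C_{\n_1+\n_3}(x),\qquad \mathcal C':=C_{\n_2+\n_4}(z),\qquad \mathcal H:=\{\mathcal C\cap C_{\n_2}(z)\ne\emptyset\}.
\]

\begin{corollary}\label{cor:H}
$-U_4(x,y,z,t)\ge\av{xy}\av{zt}\,\PP[\mathcal H]$.
\end{corollary}

\begin{proof}
Condition on $A:=C_{\n_2}(z)$, which contains $t$. Outside $A$, the current $\n_2$ is a sourceless current on $V\setminus A$ with law proportional to $w$. The conditional probability that $x\leftrightarrow z$ in $\n_1+\n_2$ is therefore $1-q_1(A)$. That of $\mathcal H$ is $1-q_0(A)$. Since $1-q_1\ge1-\sqrt{q_0}\ge\frac12(1-q_0)$, the claim follows from \eqref{eq:U4}.
\end{proof}

\subsection{An exchange argument}

The cluster $C_{\n_2}(z)$ may be much thinner than $\mathcal C'$. The second step shows that an intersection of $\mathcal C$ with $\mathcal C'$ nevertheless produces $\mathcal H$ half of the time, up to an exchange of $y$ and $t$.

\begin{lemma}\label{lem:exchange}
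For every $u\in V$ there are numbers $p_u(y,t),p_u(t,y)\ge0$, depending also on $z$, such that $p_u(y,t)+p_u(t,y)\ge1$ and
\begin{equation}\label{eq:exchange}
\av{xy}\av{zt}\,\PP[u\in\mathcal C\cap\mathcal C',\ \mathcal H]\ \ge\ \av{xu}\av{yu}\av{zu}\av{tu}\,p_u(y,t).
\end{equation}
The same inequality holds with $y$ and $t$ exchanged throughout.
\end{lemma}

\begin{proof}
Fix an ordering of $E$, and explore the cluster of $z$ in a current $\n$ as follows. Start with $X_0=\{z\}$ and $F_0=\emptyset$. At step $k$, take the first edge $e\notin F_{k-1}$ with an endpoint in $X_{k-1}$, and let $F_k=F_{k-1}\cup\{e\}$. Let $X_k=X_{k-1}\cup e$ if $\n_e>0$, and $X_k=X_{k-1}$ otherwise. The procedure ends with $X_k=C_\n(z)$.

For $D\subset V$, let $\kappa_D$ be the first $k$ with $X_k\cap D\ne\emptyset$, with $\kappa_D=\infty$ if there is none. For each $F\subset E$, the event $\{\kappa_D<\infty,\ F_{\kappa_D}=F\}$ depends only on the restriction of $\n$ to $F$.

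For a pair of currents, let $\mathcal E_D$ be the event that the exploration of the first current has $\kappa_D<\infty$, and that $u\leftrightarrow t$ in the sum without using $F_{\kappa_D}$. Apply Lemma~\ref{lem:switch} for each possible value of $F_{\kappa_D}$ and add the results. This gives
\begin{equation}\label{eq:ED}
\av{zt}\,\PP^{zt,\emptyset}[\mathcal E_D]=\av{zu}\av{ut}\,\PP^{zu,ut}[\mathcal E_D].
\end{equation}
If $(\n_2,\n_4)\in\mathcal E_D$, then $u\in\mathcal C'$ and $C_{\n_2}(z)$ meets $D$.

Now take $D=\mathcal C$, which is independent of $(\n_2,\n_4)$. Multiply \eqref{eq:ED} by $\av{xy}\ind{u\in\mathcal C}$, average over $(\n_1,\n_3)$, and use \eqref{eq:palm}. We find that the left side of \eqref{eq:exchange} is at least
\[
\av{xu}\av{yu}\av{zu}\av{tu}\ \mathbf Q\big[(\m_z,\m_t)\in\mathcal E_D\big],\qquad D=C_{\m_x+\m_y}(u).
\]
Here $\mathbf Q$ is the law of four independent currents $\m_x,\m_y,\m_z,\m_t$ with sources $xu,yu,zu,tu$.

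Let $D_y:=C_{\m_y}(u)$ and $D_t:=C_{\m_t}(u)$, and run the exploration on $\m_z$. It reaches $u$, so $\kappa_{D_y}$ and $\kappa_{D_t}$ are finite. Define
\[
p_u(y,t):=\mathbf Q[\kappa_{D_y}\le\kappa_{D_t}].
\]
Clearly $p_u(y,t)+p_u(t,y)\ge1$. Suppose that $\kappa_{D_y}\le\kappa_{D_t}$. Since $D\supset D_y$, we have $k:=\kappa_D\le\kappa_{D_t}$. If $k\ge1$, every edge of $F_k$ has an endpoint in $X_{k-1}$, which is disjoint from $D_t$. If $k=0$, then $F_k$ is empty. In both cases a path from $u$ to $t$ in $\m_t$, whose vertices all lie in $D_t$, uses no edge of $F_k$. Thus $\mathcal E_D$ occurs, and \eqref{eq:exchange} follows.
\end{proof}

\section{Reflection positivity and flat scales}

We now turn to the critical state on $\Z^3$, which is invariant under all lattice symmetries. Let
\[
g(n):=G(ne_1),\qquad \chi_n:=\sum_{x\in\Lambda_n}G(x).
\]
We use the following known properties.
\begin{itemize}
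\item[{\bf P1}] (Gaussian inequality \cite{New75}) A correlation of $2n$ spins is at most the sum, over pairings, of the products of two-point functions.
\item[{\bf P2}] (Reflection positivity \cite{FILS78}) Let $\theta$ be the reflection in a plane $\{x_i=k\}$ or $\{x_i\pm x_j=k\}$ with $k\in\Z$. Then $\av{F\cdot\theta F}\ge0$ for every real local function $F$ of the spins in one of the two closed half-spaces.
\item[{\bf P3}] (Monotonicity \cite{MM77,Sch77}) Let $\theta$ be as in {\bf P2}, or the reflection in a plane $\{x_i=k+\frac12\}$. If $x$ and $0$ lie in the same closed half-space, then $G(\theta x)\le G(x)$. In particular $g$ is nonincreasing and $g(|x_1|+|x_2|+|x_3|)\le G(x)\le g(\|x\|)$. The same holds for $\beta<\beta_c$.
\item[{\bf P4}] (Transfer matrix \cite{GJ87}, \cite[Section 5]{AD21}) There is a positive measure $\rho$ on $[0,1]\times[-\pi,\pi]^2$ such that $G(n,y)=\int\lambda^{n}e^{ip\cdot y}\,\rho(d\lambda,dp)$ for $n\ge0$ and $y\in\Z^2$.
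\item[{\bf P5}] (Sliding-scale infrared bound \cite[Theorem 5.6]{AD21}) There is $C_0<\infty$ such that $\chi_N/N^2\le C_0\,\chi_n/n^2$ for all $1\le n\le N$.
\end{itemize}

\subsection{Flat scales}

Define the nonincreasing sequence
\[
T(n):=\sup_{N\ge n}\chi_N/N^2.
\]
By {\bf P5} we have $\chi_n/n^2\le T(n)\le C_0\chi_n/n^2$. By {\bf P3} we have $G(y)\ge g(n)$ whenever $\|y\|\le n/3$. Summing over such $y$ gives
\begin{equation}\label{eq:GT}
G(x)\le g(n)\le27\,T(n)/n,\qquad n=\|x\|\ge1.
\end{equation}
Our task is thus to show that $T$ decays like a power.

\begin{definition}
Let $L\ge1$ be an integer. A scale $r=2^k$ is \emph{$L$-flat} if
\begin{enumerate}
\item[(a)] $T(2^i)\le2^{(k-i)/4}\,T(r)$ for all $0\le i\le k$, and
\item[(b)] $T(2^Lr)\ge\frac12T(r)$.
\end{enumerate}
\end{definition}

Condition (b) says that $G$ follows the law $1/|x|$ for $L$ dyadic scales above $r$. Condition (a) ensures that the bubble diagram is not dominated by the scales below $r$.

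\begin{lemma}\label{lem:flat}
There are $c,C>0$, independent of $L$ and $r$, such that if $r$ is $L$-flat and $\tau:=T(r)$, then
\begin{align}
G(x)&\le C\tau/|x| &&\text{for }\|x\|\ge r,\label{eq:up}\\
G(x)&\ge c\tau/|x| &&\text{for }r\le\|x\|\le c\,2^Lr,\label{eq:low}\\
|G(x)-G(x')|&\le C\tau/|x|^2 &&\text{for }x\sim x',\ \|x\|\ge3r,\label{eq:grad}\\
\textstyle\sum_{\|x\|\le R}G(x)^2&\le C\tau^2R &&\text{for }R\ge r.\label{eq:bubble}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{eq:up} follows from \eqref{eq:GT}.

For \eqref{eq:low}, fix an integer $M$ with $M^2\ge4C_0$. If $r\le n\le2^Lr/M$, then $\chi_n\le n^2\tau$, and by (b),
\[
\chi_{Mn}\ge M^2n^2\,T(Mn)/C_0\ge2n^2\tau.
\]
Hence $n^2\tau\le\chi_{Mn}-\chi_n\le(3Mn)^3g(n)$. Apply this with $n=|x_1|+|x_2|+|x_3|$ and use {\bf P3}.

For \eqref{eq:grad}, by symmetry it suffices to consider a pair $x,\,x+e_i$ in which $x$ has nonnegative coordinates and $x_1=\|x\|=n\ge2r$. By {\bf P3}, $G(x+e_1)\le G(x+e_i)\le G(x)$. By {\bf P4},
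\[
G(x)-G(x+e_1)\le\int\lambda^n(1-\lambda)\,d\rho=g(n)-g(n+1).
\]
The last difference is nonincreasing in $n$, so it is at most $2g(\lceil n/2\rceil)/n$. Now use \eqref{eq:up}.

Finally, \eqref{eq:GT} and $T(1)\ge1$ bound the left side of \eqref{eq:bubble} by $C\sum_{n\le R}T(n)^2$. Here $T(n)\le\tau$ for $n\ge r$, and $T(n)\le2(r/n)^{1/4}\tau$ for $n\le r$ by (a).
\end{proof}

\subsection{Homogeneous reflection positive functions}

Let $\mathcal N$ be the set of unit vectors parallel to some $e_i$ or $e_i\pm e_j$ with $i\neq j$. For $n\in\mathcal N$, let $\theta_n$ be the reflection in the plane $n^\perp$. We call a function $\Gamma$ on $\R^3\setminus\{0\}$ \emph{reflection positive} if for every $n\in\mathcal N$,
\[
\sum_{a,b}c_ac_b\,\Gamma(x_a-\theta_nx_b)\ge0
\]
for all finite families of real numbers $c_a$ and points $x_a$ with $x_a\cdot n>0$.

\begin{proposition}\label{prop:rigid}
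Let $\Gamma:\R^3\setminus\{0\}\to(0,\infty)$ be continuous, homogeneous of degree $-1$, invariant under the symmetries of the cube, and reflection positive. Then $\Gamma(x)=A/|x|$ for a constant $A$.
\end{proposition}

\begin{proof}
For each $n\in\mathcal N$ there is a positive measure $\mu_n$ on $[0,\infty)\times n^\perp$ such that
\begin{equation}\label{eq:spec}
\Gamma(sn+y)=\int e^{-s\omega+ip\cdot y}\,\mu_n(d\omega,dp),\qquad s>0,\ y\perp n.
\end{equation}
This standard representation is recalled in Appendix~\ref{app:spec}. The right side is analytic in $\{\operatorname{Re}s>0\}$, where its modulus is at most $\Gamma(n)/\operatorname{Re}s$.

We use the following fact twice. An entire function $f$ with period $\pi/2$ and with $|f(a+ib)|\le Ce^{|b|}$ is constant. Indeed, by shifting the contour, the coefficient of $e^{4ik\alpha}$ in the Fourier series of $f$ is at most $Ce^{|b|+4kb}$ for every real $b$.

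\medskip\noindent{\bf Step 1} (Coordinate planes). Let $f(\alpha):=\Gamma(\cos\alpha,\sin\alpha,0)$, which has period $\pi/2$. Fix $\alpha_0\in\frac\pi4\Z$. Let $n=(\cos\alpha_0,\sin\alpha_0,0)\in\mathcal N$ and $n'=(-\sin\alpha_0,\cos\alpha_0,0)$. By homogeneity,
\[
f(\alpha_0+\phi)=\frac{\Gamma\big((\cot\phi)\,n+n'\big)}{\sin\phi},\qquad0<\phi<\frac\pi2.
\]
For $\phi=a+ib$ with $0<a<\pi/2$ we have $\operatorname{Re}\cot\phi=\sin(2a)/(2|\sin\phi|^2)>0$. So the right side extends analytically to this strip, with modulus at most $2\Gamma(n)e^{|b|}/\sin(2a)$.

The extensions for different $\alpha_0$ agree on the real axis, hence wherever their strips overlap. The substrips $\pi/8\le a\le3\pi/8$, translated by all $\alpha_0$, cover the complex plane. Thus $f$ is entire and satisfies the above growth bound, so it is constant. With $A:=\Gamma(e_1)$ we get
\begin{equation}\label{eq:plane}
\Gamma(x_1,x_2,0)=A\,(x_1^2+x_2^2)^{-1/2}.
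\end{equation}

\medskip\noindent{\bf Step 2} (Support of the spectral measure). Let $\mu:=\mu_{e_1}$, with $p=(p_2,p_3)$. By \eqref{eq:plane},
\[
\int e^{-s\omega+ip_2y}\,d\mu=\frac A{\sqrt{s^2+y^2}}=\frac A{2\pi}\int_0^\infty\!d\omega\int_0^{2\pi}\!d\psi\ e^{-s\omega+i\omega y\cos\psi}.
\]
By uniqueness of the Fourier--Laplace transform, $|p_2|\le\omega$ holds $\mu$-almost everywhere.

\medskip\noindent{\bf Step 3} (Rotations about an axis). Fix $\varrho>0$ and $x_3\in\R$. The function $F(\alpha):=\Gamma(\varrho\cos\alpha,\varrho\sin\alpha,x_3)$ has period $\pi/2$. For $|\alpha|<\pi/2$,
\[
F(\alpha)=\int\exp\big(-\varrho(\omega\cos\alpha-ip_2\sin\alpha)+ip_3x_3\big)\,d\mu.
\]
If $\alpha=a+ib$ with $|a|<\pi/2$, then Step 2 gives
\[
\operatorname{Re}(\omega\cos\alpha-ip_2\sin\alpha)=\cos a\,(\omega\cosh b+p_2\sinh b)\ \ge\ \omega\,e^{-|b|}\cos a.
\]
So $F$ extends analytically to this strip, with $|F|\le Ae^{|b|}/(\varrho\cos a)$. By periodicity it extends to an entire function, and it is again constant. Therefore $\Gamma(x)=\Gamma\big((x_1^2+x_2^2)^{1/2},0,x_3\big)$. This equals $A/|x|$ by \eqref{eq:plane} and cubic symmetry.
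\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{thm:ursell}}

Call the four points $x,y,z,t$. Exchanging $y$ and $t$ changes none of $U_4$, $\mathsf T_S$ and $\mathsf D_S$. By Lemma~\ref{lem:exchange} we may therefore assume that
\[
\sum_{u\in S}\av{xu}\av{yu}\av{zu}\av{tu}\,p_u(y,t)\ \ge\ \tfrac12\mathsf T_S.
\]
Let $N:=|\mathcal C\cap\mathcal C'\cap S|$. Then \eqref{eq:exchange} gives $\av{xy}\av{zt}\,\EE[N\mathbf 1_{\mathcal H}]\ge\frac12\mathsf T_S$. Since $\mathcal C$ and $\mathcal C'$ are independent, \eqref{eq:two} gives $\av{xy}\av{zt}\,\EE[N^2]\le\mathsf D_S$. By Corollary~\ref{cor:H} and the Cauchy--Schwarz inequality,
\[
-U_4(x,y,z,t)\ \ge\ \av{xy}\av{zt}\,\frac{\EE[N\mathbf 1_{\mathcal H}]^2}{\EE[N^2]}\ \ge\ \frac{\mathsf T_S^2}{4\,\mathsf D_S}.\qquad\qed
\]

\subsection{Absence of flat scales}

\begin{proposition}\label{prop:noflat}
There is an integer $L$ such that no scale is $L$-flat.
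\end{proposition}

\begin{proof}
Suppose that for every $L$ there is an $L$-flat scale $r=r_L$, and let $\tau=T(r_L)$. We consider the real scales $R=2^sr$ with $s\in[L/3,2L/3]$, and write $\Av_L$ for the uniform average over $s$. As $L\to\infty$, both $R/r$ and $2^Lr/R$ tend to infinity, uniformly in $s$. For $x\in\R^3$, let $[x]$ be a nearest point of $\Z^3$.

\medskip\noindent{\bf Step 1} (The averaged two-point function is harmonic). Define
\[
\Gamma_R(x):=\frac R\tau\,G([Rx]).
\]
Let $\mathcal K\subset\R^3\setminus\{0\}$ be compact. By \eqref{eq:up}--\eqref{eq:grad}, for $L$ large and $x,x'\in\mathcal K$,
\begin{equation}\label{eq:equi}
\frac c{|x|}\le\Gamma_R(x)\le\frac C{|x|},\qquad|\Gamma_R(x)-\Gamma_R(x')|\le C_{\mathcal K}\Big(|x-x'|+\frac1R\Big).
\end{equation}
We pass to a subsequence of $L$ along which $\Av_L\Gamma_R$ converges locally uniformly to a continuous positive function $\Gamma$ on $\R^3\setminus\{0\}$.

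The function $\Gamma$ has the symmetries of the cube. It is reflection positive, by {\bf P2} applied to $F=\sum_ac_a\sigma_{[Rx_a]}$. In both statements the rounding errors are controlled by \eqref{eq:equi}.

For fixed $\lambda>0$ we have $\lambda\Gamma_R(\lambda x)=\Gamma_{\lambda R}(x)$. Replacing $R$ by $\lambda R$ shifts the range of $s$ by a constant, which changes the average by $O(1/L)$. So $\Gamma$ is homogeneous of degree $-1$. By Proposition~\ref{prop:rigid}, $\Gamma(x)=A/|x|$.

\medskip\noindent{\bf Step 2} (The averaged Ursell function does not vanish). Let $y=-\lfloor R\rfloor e_1$, $z=0$ and $t=\lfloor R\rfloor e_1$. Define
\[
W_R(x):=-\Big(\frac R\tau\Big)^2\,U_4([Rx],y,z,t),\qquad x\in\R^3.
\]
By \eqref{eq:U4}, $-U_4$ is nonnegative and is at most twice each of the three products of two-point functions. Pair $[Rx]$ with whichever of $y$ and $t$ is farther from it, and use \eqref{eq:up}. This gives
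\begin{equation}\label{eq:Wup}
0\le W_R(x)\le\frac C{1+|x|}\qquad\text{for all }x\in\R^3.
\end{equation}

Now let $x\in Q:=[0,1]\times[3,4]\times[0,1]$, and apply Theorem~\ref{thm:ursell} with
\[
S=\Z^3\cap R\big([0,1]\times[0,1]\times[3,4]\big).
\]
Every point of $S$ is at distance of order $R$ from each of $[Rx],y,z,t$. By \eqref{eq:up}, \eqref{eq:low} and \eqref{eq:bubble}, for $L$ large,
\[
\mathsf T_S\ge cR^3(\tau/R)^4,\qquad\mathsf D_S\le CR^3(\tau/R)^4\cdot\tau^2R.
\]
Hence $\mathsf T_S^2/\mathsf D_S\ge c\,(\tau/R)^2$. So $W_R\ge c_1$ on $Q$, with $c_1>0$ independent of $L$ and $R$.

Along a further subsequence, $\Av_LW_R$ converges weakly-$*$ in $L^\infty(\R^3)$ to a function $W$. It satisfies \eqref{eq:Wup} almost everywhere, and $W\ge c_1$ almost everywhere on $Q$.

\medskip\noindent{\bf Step 3} ($W$ is harmonic off a segment). Let $I$ be the segment from $-e_1$ to $e_1$. Every point outside $I$ lies in an open half-space $H=\{\pm x_i>a\}$ whose closure is disjoint from $I$. Fix such an $H$ and a real function $f\in C_c^\infty(H)$. Let $\theta$ be the reflection in $\partial H$, and $\theta_R$ the reflection in the lattice plane $\{\pm x_i=\lfloor aR\rfloor\}$. Put
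\[
\Phi:=\int\Delta f(x)\,\sigma_{[Rx]}\,dx,\qquad\Psi:=\sigma_y\sigma_z\sigma_t-\av{zt}\sigma_y-\av{yt}\sigma_z-\av{yz}\sigma_t.
\]
Since $U_4(u,y,z,t)=\av{\sigma_u\Psi}$, we have
\[
\int W_R\,\Delta f=-(R/\tau)^2\av{\Phi\Psi}.
\]
For $L$ large, $\Phi$ and $\Psi$ depend on spins on opposite sides of the lattice plane. By {\bf P2} and the Cauchy--Schwarz inequality,
\[
\av{\Phi\Psi}^2\le\av{\Phi\cdot\theta_R\Phi}\,\av{\Psi\cdot\theta_R\Psi}.
\]
The points $y,z,t$ and their mirror images are at mutual distances of order $R$. So {\bf P1} and \eqref{eq:up} give $\av{\Psi\cdot\theta_R\Psi}\le C_H(\tau/R)^3$. Using \eqref{eq:equi} for the rounding errors, we obtain
\[
\Big(\int W_R\,\Delta f\Big)^2\le C_H\,\frac R\tau\,\av{\Phi\cdot\theta_R\Phi}=C_H\iint\Delta f(x)\,\Delta f(x')\,\Gamma_R(x-\theta x')\,dx\,dx'+O(1/R).
\]
Apply $\Av_L$, use Jensen's inequality on the left, and let $L\to\infty$. By Step 1,
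\[
\Big(\int W\,\Delta f\Big)^2\le C_H\iint\Delta f(x)\,\Delta f(x')\,\frac A{|x-\theta x'|}\,dx\,dx'=0,
\]
because $x\mapsto1/|x-\theta x'|$ is harmonic in $H$ when $x'\in H$. By Weyl's lemma, $W$ agrees almost everywhere with a harmonic function on $\R^3\setminus I$.

\medskip\noindent{\bf Step 4} (Contradiction). The potential $P(x):=\int_{-1}^1|x-se_1|^{-1}\,ds$ is positive and harmonic outside $I$, and it tends to $+\infty$ as $x$ approaches $I$. The function $W$ is bounded and tends to zero at infinity. By the maximum principle, $W\le\varepsilon P$ outside $I$ for every $\varepsilon>0$. Hence $W=0$, which contradicts $W\ge c_1$ on $Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $L$ be given by Proposition~\ref{prop:noflat}. The sequence $a_k:=\log_2\big(T(1)/T(2^k)\big)$ is nondecreasing, with $a_0=0$. Fix $N>L$. We count the indices $k\in\{1,\dots,N\}$ at which $2^k$ satisfies conditions (a) and (b).

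Condition (a) says that $k/4-a_k\ge i/4-a_i$ for all $i\le k$. The running maximum of $k/4-a_k$ increases only at such indices, and by at most $1/4$ each time. At $k=N$ it is at least $N/4-a_N$. So at least $N-4a_N$ indices satisfy (a).

No index satisfies both conditions, so each of these has $a_{k+L}-a_k>1$. Since $\sum_{k=1}^{N-L}(a_{k+L}-a_k)\le La_N$, there are at most $La_N+L$ such indices in $\{1,\dots,N\}$. Therefore $N-4a_N\le La_N+L$, that is,
\[
a_N\ge\frac{N-L}{L+4}.
\]
This gives $T(n)\le Cn^{-\eta_0}$ with $\eta_0=1/(L+4)$. By \eqref{eq:GT}, the bound \eqref{eq:main} holds at $\beta_c$. It holds for $\beta<\beta_c$ by Griffiths' inequality. \qed

\subsection{Proof of Corollary~\ref{cor:nu}}

By Griffiths' inequality the two-point function is supermultiplicative along an axis. Together with {\bf P3}, this gives $\av{\sigma_0\sigma_x}_{\beta,0}\le e^{-\|x\|/\xi(\beta)}$. Choose $\varepsilon>0$ with $(1-\varepsilon)(1+\eta_0)=1+\eta$. Taking a geometric mean with \eqref{eq:main},
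\[
\chi(\beta)\le1+C\sum_{x\ne0}\|x\|^{-1-\eta}\,e^{-\varepsilon\|x\|/\xi(\beta)}\le1+C\,\xi(\beta)^{2-\eta}.
\]
The claim follows from the mean field bound $\chi(\beta)\ge c/(\beta_c-\beta)$ \cite{GJ74,Aiz82}. \qed

\subsection{Proof of Theorem~\ref{thm:mag}}

Fix $h>0$ and an integer $\ell\ge1$. Consider the model at $\beta_c$ in a box $\Lambda\supset\Lambda_\ell$ with free boundary conditions. Represent the field by a ghost vertex $\gh$, joined to each site with coupling $h$, and let $V=\Lambda\cup\{\gh\}$. Write
\[
m_u:=\av{u\gh},\qquad G_h(u,v):=\av{uv}-m_um_v,\qquad\underline m:=\min_{u\in\Lambda_\ell}m_u.
\]
By the switching lemma and a decomposition according to the cluster of $\gh$,
\begin{equation}\label{eq:trunc}
G_h(u,v)=\av{uv}\,\PP^{uv,\emptyset}[u\nleftrightarrow\gh]=\EE^{\emptyset,\emptyset}\big[\av{uv}_{V\setminus C(\gh)}\big]\le G(u-v).
\end{equation}
Below, $q_0$ and $q_1$ are the quantities of Lemma~\ref{lem:CS} with $x=y=\gh$.

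\medskip\noindent{\bf Step 1} (The ghost cluster meets long paths). Under $\PP^{\emptyset,\emptyset}$, the switching lemma gives the events $u\leftrightarrow\gh$ and $u\leftrightarrow v$ the probabilities $m_u^2$ and $\av{uv}^2$. The event $\{u\leftrightarrow v,\ u\nleftrightarrow\gh\}$ has probability $\EE^{\emptyset,\emptyset}\big[\av{uv}_{V\setminus C(\gh)}^2\big]$, which is at least $G_h(u,v)^2$ by \eqref{eq:trunc}. Hence
\[
\PP^{\emptyset,\emptyset}[u,v\in C(\gh)]\ \le\ \av{uv}^2-G_h(u,v)^2\ \le\ m_u^2m_v^2+2m_um_v\,G(u-v).
\]

Let $A\subset\Lambda$ be a connected set which contains $0$ and is not contained in $\Lambda_\ell$. Choose $u_1,\dots,u_\ell\in A$ with $\|u_i\|=i$. The variable $\sum_im_{u_i}^{-2}\,\ind{u_i\in C(\gh)}$ has mean $\ell$. By \eqref{eq:main}, its variance is at most $2\underline m^{-2}\sum_{i,j}G(u_i-u_j)\le C\ell/\underline m^2$. Chebyshev's inequality gives $q_0(A)\le C/(\underline m^2\ell)$, and Lemma~\ref{lem:CS} gives
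\begin{equation}\label{eq:q1}
q_1(A)\le\frac C{\underline m\sqrt\ell}.
\end{equation}

\medskip\noindent{\bf Step 2} (A bound on the susceptibility). For $x\in\Lambda\setminus\Lambda_\ell$, take a pair $(\n_1,\n_2)$ with sources $0x$ and $\emptyset$ in which $0\nleftrightarrow\gh$. Change the value of $\n_1$ on the edge $\{x,\gh\}$ from $0$ to $1$. This multiplies the weight by $h$ and turns the sources of $\n_1$ into $0\gh$. The map is injective, jointly in $x$ and the currents. Indeed, in the new pair, $x$ is the only site that is connected to $0$ within $\Lambda$ and has nonzero current on its ghost edge.

Let $A$ be the set of sites connected to $0$ by $\n_1$ within $\Lambda$, and let $\n_1'$ be the restriction of $\n_1$ to $V\setminus A$. In the new pair, $A\not\subset\Lambda_\ell$, and the cluster of $\gh$ in $\n_1'+\n_2$ avoids $A$. Under $\PP^{0\gh,\emptyset}$, given $A$, the current $\n_1'$ is a sourceless current on $V\setminus A$ with law proportional to $w$. So the avoidance has conditional probability $q_1(A)$. By \eqref{eq:trunc} and \eqref{eq:q1},
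\[
h\sum_{x\notin\Lambda_\ell}G_h(0,x)\ \le\ \frac{C\,m_0}{\underline m\sqrt\ell}.
\]
The sum over $x\in\Lambda_\ell$ of $G_h(0,x)$ is at most $\chi_\ell\le C\ell^{2-\eta_0}$. Thus
\[
h\,\partial_hm_0\ \le\ Ch\,\ell^{2-\eta_0}+\frac{C\,m_0}{\underline m\sqrt\ell}.
\]

\medskip\noindent{\bf Step 3} (The critical isotherm). By the GHS inequality \cite{GHS70}, $m_0$ is concave in $h$, so $m_0(2h)-m_0(h)\le h\,\partial_hm_0(h)$. As $\Lambda\uparrow\Z^3$, both $m_0$ and $\underline m$ tend to $m(\beta_c,h)>0$. For $h\le1$, choose $\ell=\lceil h^{-2/(5-2\eta_0)}\rceil$. We get
\[
m(\beta_c,2h)-m(\beta_c,h)\le C\,h^{1/(5-2\eta_0)}.
\]
Sum this over the fields $h/2,h/4,\dots$ and use $m^*(\beta_c)=0$ \cite{ADS15}. This proves the first bound for $h\le1$. For $h>1$ it is trivial.

\medskip\noindent{\bf Step 4} (The spontaneous magnetization). We use the extrapolation argument of \cite{AF86}. On a torus, the GHS inequality gives $\partial_\beta m\le6m\,\partial_hm$. Fix $\beta>\beta_c$ and $h>0$, and let $M$ be the torus magnetization at $(\beta,h)$. The function $\varphi(s):=m(\beta-s,\,h+6Ms)$ satisfies $\varphi(0)=M$ and $\varphi'\ge6(M-\varphi)\,\partial_hm$. Hence $\varphi(\beta-\beta_c)\ge M$.

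Let the size of the torus tend to infinity, using the uniqueness of the Gibbs state in a positive field. Then let $h\searrow0$. We obtain
\[
m^*(\beta)\ \le\ m\big(\beta_c,\,6(\beta-\beta_c)m^*(\beta)\big)\ \le\ C\big((\beta-\beta_c)\,m^*(\beta)\big)^{1/(5-2\eta_0)},
\]
which rearranges to the second bound. \qed

\appendix
\bigskip
\noindent{\LARGE\bf Appendix}

\section{The probability that a cluster contains two points}\label{app:two}

For the reader's convenience we include the proof of \eqref{eq:two}, following \cite{AD21}. By \eqref{eq:palm}, its left side equals $\av{xu}\av{uy}\,\PP^{xu,uy}[v\leftrightarrow u]$. Under $\PP^{\emptyset,\emptyset}$, define the $[0,1]$-valued variables
\[
\alpha:=\frac{\av{xu}_{V\setminus C(v)}}{\av{xu}},\qquad\alpha':=\frac{\av{uy}_{V\setminus C(v)}}{\av{uy}}.
\]
Decompose according to the cluster of $v$. This shows that the event $v\nleftrightarrow u$ has probability $\EE^{\emptyset,\emptyset}[\alpha\alpha']$ under $\PP^{xu,uy}$, probability $\EE^{\emptyset,\emptyset}[\alpha]$ under $\PP^{xu,\emptyset}$, and probability $\EE^{\emptyset,\emptyset}[\alpha']$ under $\PP^{\emptyset,uy}$. Since $1-\alpha\alpha'\le(1-\alpha)+(1-\alpha')$, another use of \eqref{eq:palm} gives
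\[
\PP^{xu,uy}[v\leftrightarrow u]\ \le\ \frac{\av{xv}\av{vu}}{\av{xu}}+\frac{\av{uv}\av{vy}}{\av{uy}},
\]
which is the claim.

\section{From reflection positivity to the spectral representation}\label{app:spec}

We recall the standard derivation of \eqref{eq:spec}; see \cite{GJ87}. Fix $n\in\mathcal N$ and let $k(s,y):=\Gamma(sn+y)$ for $s>0$ and $y\perp n$. This function is continuous, even in $y$, and bounded on $\{s\ge s_0\}$ for each $s_0>0$. By reflection positivity there is a complex Hilbert space spanned by vectors $v_{s,y}$ with inner products $k(s+s',y-y')$.

The shifts in $y$ define a strongly continuous unitary group. The shifts $P_a:v_{s,y}\mapsto v_{s+a,y}$, $a\ge0$, are symmetric, so $\|P_av\|^2\le\|v\|\,\|P_{2a}v\|$ for every finite linear combination $v$. Iterating this inequality and using $\sup_a\|P_av\|<\infty$ gives $\|P_av\|\le\|v\|$. Thus $(P_a)$ is a strongly continuous semigroup of self-adjoint contractions that commutes with the unitary group.

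The joint spectral measure $\mu^{(s)}$ of $v_{s,0}$ satisfies
\[
k(2s+a,y)=\int e^{-a\omega+ip\cdot y}\,\mu^{(s)}(d\omega,dp),\qquad a\ge0.
\]
By uniqueness of the Fourier--Laplace transform, $\mu_n:=e^{2s\omega}\mu^{(s)}$ does not depend on $s$. This measure satisfies \eqref{eq:spec}.

\end{document}
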